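\documentclass{article}
\usepackage[a4paper,textwidth=15cm,textheight=21.5cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Def}{\mathcal{D}}
\newcommand{\Gap}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Bry}{Bry}
\DeclareMathOperator{\Vol}{Vol}
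\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\begin{document}
\title{Ancient solutions with nonnegative sectional curvature\\ and a cylinder as asymptotic shrinker}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ancient Ricci flows with nonnegative sectional curvature whose asymptotic shrinker is a round cylinder $\sph^{n-k}\times\R^k$. We prove that they are $SO(n-k+1)$-symmetric. We then show that the curvature operator is nonnegative if $k\le3$. For arbitrary $k$, it is nonnegative if the dominant mode is linear, or is quadratic of full rank. As a consequence, we classify all noncompact four-dimensional ancient flows with bounded nonnegative sectional curvature and bounded Nash entropy.
\end{abstract}

\section{Introduction}
Singularities of the Ricci flow $\partial_tg=-2\Ric$ are modeled on noncollapsed ancient solutions. The best understood models are Perelman's $\kappa$-solutions \cite{Per02}, which are required to have nonnegative curvature operator. In dimension three this is the same as nonnegative sectional curvature. In higher dimensions the sectional condition is weaker: the flow does not preserve it in general \cite{Ni04}, and Hamilton's Harnack inequality is not available. We ask whether the weaker condition admits any new cylindrical models.

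\begin{definition}
An ancient solution $(M^n,g(t))_{t\le0}$ on a connected manifold is a \emph{sectional $\kappa$-solution} if it is complete and nonflat, has nonnegative sectional curvature, has bounded curvature on compact time intervals, and has Nash entropy bounded from below. By an \emph{asymptotic shrinker} we mean a tangent flow at infinity in the sense of \cite{Bam20b}.
\end{definition}

Every $\kappa$-solution is a sectional $\kappa$-solution, and for it this notion of asymptotic shrinker agrees with Perelman's \cite{CMZ21}.

Hebbar \cite{Heb26} showed that a $\kappa$-solution with asymptotic shrinker $\sph^{n-1}\times\R$, $n\ge4$, is uniformly PIC at early times. By \cite{BN23,BDNS23} it is then the cylinder, the Bryant soliton, or Perelman's solution. For general $k$, Bamler--Lai \cite{BL26} proved that a flow asymptotic to $\sph^{n-k}\times\R^k$, other than the cylinder itself, has a dominant mode that is linear or quadratic in $x\in\R^k$. They classified the $\kappa$-solutions with linear mode and constructed ovals with quadratic mode. Li--Qu--Song--Wu \cite{LQSW26} then classified all four-dimensional $\kappa$-solutions. These classifications assume nonnegative curvature operator. Under the sectional condition, the closest result is due to Deng \cite{Den26}, who classified four-dimensional noncollapsed steady solitons.

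We make no soliton assumption and work in all dimensions. We say that the quadratic mode has \emph{full rank} if the rescaled spherical metric is multiplied, to leading order, by $1-a(|x|^2-2k)/\log|t|$ with $a>0$. This is the behavior of the compact ovals; see Theorem~\ref{thm:BL} and \cite[\S2.1]{LQSW26}.

\begin{theorem}\label{thm:main}
Let $(M^n,g(t))_{t\le0}$ be a sectional $\kappa$-solution with asymptotic shrinker $\sph^{n-k}\times\R^k$, where $1\le k\le n-2$. Then $SO(n-k+1)$ acts isometrically on the flow, with principal orbits $\sph^{n-k}$. Moreover, the curvature operator is nonnegative in each of the following cases:
\begin{enumerate}[(i)]
\item $k\le3$;
\item the linear mode is dominant, in which case the flow is $\Bry^{n-k+1}\times\R^{k-1}$ up to scaling;
\item the quadratic mode is dominant and has full rank, in which case $M$ is compact.
\end{enumerate}
\end{theorem}

Case (i) shows that Hebbar's theorems hold under the sectional condition, and it covers every cylinder in dimensions $n\le5$. In dimension four we can also drop the assumption on the shrinker when $M$ is noncompact.

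\begin{theorem}\label{thm:four}
Let $(M^4,g(t))_{t\le0}$ be a sectional $\kappa$-solution.
\begin{enumerate}[(a)]
\item If $M$ is noncompact, then up to scaling and time translation its universal cover is $\sph^2\times\R^2$, $\sph^3\times\R$, $\Bry^3\times\R$, the product of Perelman's three-dimensional solution with $\R$, $\Bry^4$, or one of Lai's steady solitons.
\item If $M$ is compact and has a round cylinder as an asymptotic shrinker, then the flow is Perelman's solution or a Bamler--Lai oval.
\end{enumerate}
\end{theorem}

One would like nonnegative curvature operator in Theorem~\ref{thm:main} without any case distinction. We do not achieve this. If $k\ge4$ and the dominant mode is quadratic but not of full rank, we obtain only the symmetry.

Several ideas in the proof come from earlier work. Evolving approximate Killing fields by a heat equation, improving them on necks, and using their Lie brackets are due to Brendle and Brendle--Naff \cite{Bre20,BN23}. The weight $R^{-\delta}$ is adapted from \cite[Lemma~2.2]{LQSW26}, where it is constructed for four-dimensional flows with $\Rm\ge0$ using the Harnack inequality. Here we construct it without that inequality, and we turn the improvement of symmetry into a single contraction estimate by means of Whitehead's lemma. The passage from the sectional condition to $\Rm\ge0$ through simple eigenvectors also occurs in \cite{Den26}. The barrier argument in Section~\ref{sec:compact} follows the strategy of \cite{ADS19,ABDS22}.

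\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains curvature estimates and a weighted estimate for the Lichnerowicz heat equation. Section~\ref{sec:symmetry} proves the symmetry and case (i). Case (ii) and Theorem~\ref{thm:four}(a) are proved in Section~\ref{sec:noncompact}. Case (iii) and Theorem~\ref{thm:four}(b) are proved in Section~\ref{sec:compact}.

\section{Preliminaries}\label{sec:prelim}
Unless stated otherwise, $(M^n,g(t))$ is as in Theorem~\ref{thm:main}. We put $m=n-k$ and $\Box=\partial_t-\Delta$. On $\Cyl=\sph^m\times\R^k$ we write
\[
\bar g(t)=\bar g_S(t)+g_{\R^k},\qquad \bar g_S(t)=2(m-1)|t|\,g_{\sph^m},
\]
and we fix $o\in\sph^m\times\{0\}$. Note that $|\Rm|\le CR$, and that $R>0$ by the strong maximum principle.

We use the theory of \cite{Bam20a,Bam20b}, which applies to our flows by \cite[Appendix~A]{Bam21}. The Nash entropy $\mathcal N_{x,t}(\tau)$ is nonincreasing in $\tau$. Its limit is independent of $(x,t)$ and equals the entropy of the asymptotic shrinker \cite{Bam20b,MZ21}. Hence, if $\Theta_m$ is the Gaussian density of $\sph^m$,
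\begin{equation}\label{eq:entropy}
\mathcal N_{x,t}(\tau)\ge\log\Theta_m\ge\log(2/e)>-\log2 .
\end{equation}
This bound passes to limits of rescalings. By \cite[Theorem~6.1]{Bam20a} it gives $\kappa>0$ such that $\Vol B_t(x,\rho)\ge\kappa\rho^n$ whenever $R\le\rho^{-2}$ on $B_t(x,\rho)$.

\begin{theorem}[{\cite[Theorems 1.1, 1.3, 1.4, 1.10 and \S1.4]{BL26}}]\label{thm:BL}
There is $p\in M$ such that
\begin{equation}\label{eq:blowdown}
(M,\lambda^{-1}g(\lambda t),p)_{t<0}\to(\Cyl,\bar g(t),o)_{t<0}\qquad\text{as }\lambda\to\infty
\end{equation}
in the smooth Cheeger--Gromov sense. If the flow is not the cylinder, one of the following holds.
\begin{enumerate}[(a)]
\item The linear mode is dominant. Let $g'(t)$ be the flow on $\Bry^{m+1}\times\R^{k-1}$, and let $y$ be the time-$t$ distance to $\{\mathrm{tip}\}\times\R^{k-1}$. After rescaling there are embeddings $\psi_t:\{y>Y_0\}\to M$, agreeing on their common domains, such that $|\nabla^j(\psi_t^*g(t)-g'(t))|\le C_je^{-c_jy}$ for all $j$. If $\Rm\ge0$, the two flows are isometric.
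\item The quadratic mode is dominant. In charts in which the $\R^k$-coordinate of $p$ stays bounded,
\[
|t|^{-1}g(t)=\bar g(-1)+\frac{P_t(x)\,\bar g_S(-1)+E_t+o(1)}{\log|t|}\qquad\text{in }C^\infty_{\mathrm{loc}} .
\]
Here $P_t$ is a bounded family of quadratic Hermite polynomials, and $E_t$ is a bounded family of constant symmetric tensors on $\R^k$.
\end{enumerate}
\end{theorem}

Full rank means that $P_t\to-a(|x|^2-2k)$ for some $a>0$. We set $\varrho=d_t(p,\cdot)/\sqrt{|t|}$.

We first obtain local curvature bounds without the Harnack inequality.

\begin{lemma}\label{lem:curvature}
For every $D$ there is $C$ such that $R(x,t)\le\rho^{-2}$ implies $|\Rm|\le C\rho^{-2}$ on $B_t(x,D\rho)\times[t-\rho^2/C,t]$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We claim that an ancient flow with bounded nonnegative sectional curvature, satisfying \eqref{eq:entropy} and having positive asymptotic volume ratio at its final time, is flat.

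Suppose that a tangent flow at infinity has a singular point. Taking iterated tangent cones \cite{Bam20b}, we obtain as a limit of rescalings a non-Euclidean Ricci-flat cone $\R^j\times C(Z)$ with $Z$ smooth. Its regular part has nonnegative sectional curvature, so it is flat. Hence $Z$ is a spherical space form with group $\Gamma\ne1$. The cone has entropy $-\log|\Gamma|$, contrary to \eqref{eq:entropy}.

The tangent flow is therefore a smooth shrinker, and the convergence is smooth. On a compact time interval distances change by a bounded amount \cite[Lemma~8.3]{Per02}, and the volume form decreases. So the lower bound for the asymptotic volume ratio holds at all earlier times, and by Bishop--Gromov it passes to the shrinker. By \cite[Corollary~1.1]{CN09} the shrinker is $\R^n$. Thus the entropy vanishes and the flow is flat.

\textbf{Step 2.} If $\Vol B_t(y,\rho)\ge v\rho^n$, then $R(y,\cdot)\le C(v)\rho^{-2}$ on $[t-\rho^2/C(v),t]$. For $\Rm\ge0$ this is \cite[Corollary~11.6]{Per02}; see \cite[Corollary~45.1]{KL08}. That proof uses the curvature assumption only through $\Ric\ge0$, the bound $|\Rm|\le CR$, and the vanishing of the asymptotic volume ratio of a nonflat ancient blow-up limit with bounded curvature. Step~1 supplies the last fact, so the proof applies here.

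\textbf{Step 3.} Given $(x,t)$, define $\rho_0$ by $\sup_{B_t(x,\rho_0)}R=\rho_0^{-2}$. Then $\Vol B_t(x,\rho_0)\ge\kappa\rho_0^n$. Suppose that $\rho_0^2R(x,t)\to0$ along a sequence, and rescale so that $\rho_0=1$ and $t=0$. Step~2 and Bishop--Gromov give a smooth limit on $B_0(x,2)\times[-\tau,0]$ for some $\tau>0$. Its scalar curvature is nonnegative, vanishes at $(x,0)$, and equals $1$ at another point of time $0$. This contradicts the strong maximum principle.

Hence $\rho_0\ge cR(x,t)^{-1/2}$. If $R(x,t)\le\rho^{-2}$, Bishop--Gromov now gives $\Vol B_t(y,\rho)\ge c(D)\rho^n$ for all $y\in B_t(x,D\rho)$, and Step~2 applies.
\end{proof}

Shi's estimates give
\begin{equation}\label{eq:derivatives}
|\nabla R|\le CR^{3/2},\qquad|\partial_tR|+|\Delta R|\le CR^2 .
\end{equation}
The second variation argument of \cite[Lemma~8.3]{Per02}, used at each endpoint with its own curvature scale, gives
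\begin{equation}\label{eq:distance}
0\le-\partial_td_t(x,y)\le C\bigl(R(x,t)^{1/2}+R(y,t)^{1/2}\bigr).
\end{equation}

Let $\Gap=R-2\lambda_{\max}(\Ric)$. For a unit vector $e$, the number $\frac12R-\Ric(e,e)$ is the sum of the sectional curvatures of the coordinate planes in any orthonormal basis of $e^\perp$. Thus $\Gap\ge0$.

\begin{lemma}\label{lem:weight}
There is $\delta\in(0,1)$ such that $(\partial_t+\Delta-\Gap)R^{-\delta}\le-\frac\delta2R^{1-\delta}$.
\end{lemma}

\begin{proof}
We claim that for some $\eta>0$,
\begin{equation}\label{eq:gap}
\Gap\le\eta R\quad\Longrightarrow\quad\partial_tR+\Delta R-2|\nabla R|^2/R\ge\tfrac12R^2 .
\end{equation}
Otherwise, rescale a sequence of counterexamples so that $R=1$ and $\Gap\to0$. By Lemma~\ref{lem:curvature} we get a complete limit at time $0$, with a limit flow on a backward neighborhood of each compact set. It has $R>0$ by \eqref{eq:derivatives}.

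At the base point the nonnegative tensor $T=\frac12Rg-\Ric$ has a unit null vector $e$. All sectional curvatures in $e^\perp$ vanish there. So if $a_i\ge0$ are the eigenvalues of the Jacobi operator of $e$ on $e^\perp$, the Ricci eigenvalues are the $a_i$ and $\sum a_i$. In an evolving orthonormal frame,
\[
0\ge(\Box T)(e,e)=|\Ric|^2-2\sum a_i^2=\sum_{i\ne j}a_ia_j .
\]
Thus $\Ric$ has rank two at the base point. Since the sectional curvature is nonnegative, the strong maximum principle applies to $\Ric$ \cite{Ham86,Ni04}. It shows that the universal cover of the limit splits as $\Sigma^2\times\R^{n-2}$.

A minimizing geodesic of length $d$ in $\Sigma$ contains a point with $R\le Cd^{-2}$, by the second variation formula. By Lemma~\ref{lem:curvature}, the same bound holds at its endpoints with a larger constant. So $\Sigma$ is compact and $R\le C(\diam\Sigma)^{-2}$.

Lemma~\ref{lem:curvature} now extends the limit backward for a definite time. The splitting and the last bound persist, and $\diam\Sigma$ increases backward in time, so this can be repeated indefinitely. We obtain a compact ancient surface with $R\diam^2\le C$, which is round by \cite{DHS12}. On it the left side of the inequality in \eqref{eq:gap} equals $R^2$, a contradiction.

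Finally,
\[
(\partial_t+\Delta)R^{-\delta}=-\delta R^{-1-\delta}\bigl(\partial_tR+\Delta R-(1+\delta)|\nabla R|^2/R\bigr).
\]
Where $\Gap\le\eta R$ we use \eqref{eq:gap}. Elsewhere \eqref{eq:derivatives} gives $(\partial_t+\Delta-\Gap)R^{-\delta}\le(C\delta-\eta)R^{1-\delta}$, which suffices for small $\delta$.
\end{proof}

Put $q=1+\delta/4$. For a symmetric $2$-tensor $h$, define the scale-invariant norm
\[
\|h\|_t^q=|t|^{-n/2}\int_M|h|^q\,(|t|R)^{-\delta}e^{-\varrho}\,dV_{g(t)} .
\]

\begin{proposition}\label{prop:weighted}
There are $t_*<0$, $A\ge10$ and $C$ such that every bounded solution of the Lichnerowicz heat equation $\partial_th=\Delta_Lh$ satisfies, for $t\le t_*$,
\begin{equation}\label{eq:weighted}
|t|\frac d{dt}\|h\|_t^q\le C\|h\|_t^q,\qquad
|t|\frac d{dt}\|h\|_t^q\le-\|h\|_t^q+C\sup_{\{\varrho\le A\}}|h|^q .
\end{equation}
\end{proposition}

\begin{proof}
In an eigenbasis of $h$ we have $\sum R_{ijij}h_ih_j\le\sum\Ric_{ii}h_i^2$. Hence $\Box|h|\le(R-\Gap)|h|$, and $f=|h|^q$ satisfies weakly
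\[
\Box f-Rf\le\Bigl(\frac\delta4R-\Gap\Bigr)f-\frac{q-1}q\frac{|\nabla f|^2}f .
\]
Let $\Psi=R^{-\delta}$, which grows at most polynomially by \eqref{eq:derivatives}. We have
\[
\int(\Psi\Delta f-f\Delta\Psi)e^{-\varrho}=\int\langle\Psi\nabla f-f\nabla\Psi,\nabla\varrho\rangle e^{-\varrho},
\]
with $|\nabla\varrho|\le|t|^{-1/2}$ and $|\nabla\Psi|\le CR^{1/2}\Psi$. By \eqref{eq:blowdown} and \eqref{eq:distance},
\[
-\partial_t\varrho\le C\sqrt{R/|t|}+(C-\varrho/2)/|t| .
\]
We absorb the term containing $\nabla f$ by Young's inequality and apply Lemma~\ref{lem:weight}. This gives
\[
\frac d{dt}\int f\Psi e^{-\varrho}\,dV\le\int\Bigl(-\frac\delta4R+C\sqrt{\frac R{|t|}}+\frac{C-\varrho/2}{|t|}\Bigr)f\Psi e^{-\varrho}\,dV
\le\int\frac{C'-\varrho/2}{|t|}f\Psi e^{-\varrho}\,dV .
\]
The first inequality follows. For the second, take $A$ large and use \eqref{eq:blowdown} on $\{\varrho\le A\}$.
\end{proof}

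\section{Rotational symmetry}\label{sec:symmetry}
We evolve vector fields by
\begin{equation}\label{eq:vector}
\partial_tV=\Delta V+\Ric(V)=\operatorname{div}(\Lie_Vg)-\tfrac12\nabla\tr(\Lie_Vg).
\end{equation}
Then $\Lie_Vg$ solves the Lichnerowicz heat equation \cite{Bre20}. We also use the standard identity
\begin{equation}\label{eq:korn}
\nabla^2V=\Rm*V+g*\nabla(\Lie_Vg).
\end{equation}
Integrated along geodesics, it controls $V$ on compact sets by $\Lie_Vg$ and the $1$-jet of $V$ at one point.

Let $\beta=\frac1{2(m-1)}$. On $(\Cyl,\bar g(t))$, equation \eqref{eq:vector} is solved by the Killing fields and by
\begin{equation}\label{eq:Y}
Y=\sum B_{ij}x_i\partial_j+|t|^{(2-m)\beta}\operatorname{grad}_{\sph^m}\theta ,
\end{equation}
where $B$ is a symmetric matrix and $\theta$ is a first spherical harmonic. We write $\tr_S$ for the trace over the spherical directions.

\begin{lemma}\label{lem:cylinder}
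Let $h$ solve the Lichnerowicz heat equation on $\Cyl\times[-\frac12,0)$, with at most exponential growth on compact time intervals. Suppose that at $t=-\frac12$ we have $|h|\le e^{2|x|}$ and $\int_{\sph^m\times\{x\}}\tr_Sh=0$ for all $x$. Then there is $Y$ as in \eqref{eq:Y}, with $|B|+|\theta|\le C$, such that
\[
|h-\Lie_Y\bar g|\le C|t|^\beta\qquad\text{for }|x|\le2A\sqrt{|t|}.
\]
Here $C$ depends only on $n$ and $A$.
\end{lemma}

\begin{proof}
Split $h$ into its Euclidean, mixed, trace-free spherical, and pure-trace spherical parts. In evolving orthonormal frames they satisfy
\[
\partial_th=\Delta_{\R^k}h+\frac\beta{|t|}(\Delta_{\sph^m}+c)h,
\]
with $c=0,\,0,\,-2,\,2(m-1)$ respectively. Here $\Delta_{\sph^m}$ is the rough Laplacian of the unit sphere. The component of $h$ in an eigenspace of $-(\Delta_{\sph^m}+c)$ with eigenvalue $\nu$ is therefore $|t|^{\nu\beta}$ times a solution of the heat equation on $\R^k$.

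The rough Laplacian on $1$-forms has first eigenvalue $1$, and the scalar eigenvalues are $0,m,2(m+1),\dots$. So $\nu\ge1$, with three exceptions. The sum of the components with $\nu\ge1$ is $O(|t|^\beta)$ on bounded sets.

The exceptions are $\nu=0$ in the Euclidean part, and $\nu=2-m$ and $\nu=-2(m-1)$ in the pure-trace part. The last vanishes by hypothesis. In the first two, replace the solution of the heat equation by its value at $(x,t)=(0,0)$. The resulting tensor has the form $\Lie_Y\bar g$. For $|x|\le2A\sqrt{|t|}$, the errors are $O(|t|^{1/2})$ and $O(|t|^{(2-m)\beta+1/2})=O(|t|^\beta)$.
\end{proof}

Fix charts $\Phi_\lambda$ realizing \eqref{eq:blowdown}. Let $\lambda_i\to\infty$ and $g_i(t)=\lambda_i^{-1}g(\lambda_it)$. Let $Y$ be a Killing field of $\Cyl$ or a field of the form \eqref{eq:Y}. We \emph{transplant} $Y$ as follows. Cut off $Y(-1)$ at radii tending slowly to infinity, push it forward by $\Phi_{\lambda_i}$, and let $Y_i$ be the bounded solution of \eqref{eq:vector} for $g_i$ with this value at $t=-1$. Since $Y$ grows linearly,
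\begin{equation}\label{eq:transplant}
\limsup_i\|\Lie_{Y_i}g_i\|_{-1}\le C\sup_{t=-1}|\Lie_Y\bar g| .
\end{equation}
By Proposition~\ref{prop:weighted} and parabolic regularity, $\Lie_{Y_i}g_i$ subconverges on $\Cyl\times[-1,0)$ to a solution of at most exponential growth. By uniqueness in that class, the limit is $\Lie_Y\bar g$. Integrating \eqref{eq:vector} in time shows that $Y_i\to Y$ locally smoothly.

Let $\g=\mathfrak{so}(m+1)$, let $\mathfrak k$ be the Lie algebra of Killing fields of $\Cyl$, and let $U=\{|x|\le1\}\subset\Cyl$. Call a homomorphism $\g\to\mathfrak k$ \emph{standard} if it is an isomorphism onto the rotation fields of the sphere. The standard homomorphisms form a compact set.

Fix $\eps_0>0$ so small that every homomorphism $\g\to\mathfrak k$ within $\eps_0$ of this set in $C^2(U)$ is standard. This is possible because its spherical component is injective, while its Euclidean component $\phi$ satisfies $|\phi|\le C|\phi|^2$, as $[\g,\g]=\g$.

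\begin{definition}
A \emph{test family at scale $\lambda$} is a family $(V_a)_{a\in\g}$, linear in $a$, of solutions of \eqref{eq:vector} on $M\times[-\lambda,0]$ that are bounded with all derivatives. We require $\Phi_\lambda^*V(-\lambda/2)$ to be within $\eps_0$ of a standard homomorphism in $C^2(U)$. Put $W_{ab}=[V_a,V_b]-V_{[a,b]}$. The \emph{defect} of $V$ is
\[
\|\Lie_Vg\|_{-\lambda}+\|\Phi_\lambda^*W(-\lambda/2)\|_{C^1(U)},
\]
where the norms are summed over a fixed basis of $\g$. Let $\Def(\lambda)$ be the infimum of the defects.
\end{definition}

Transplanting the rotation fields shows that $\Def(\lambda)\to0$ as $\lambda\to\infty$.

\begin{proposition}\label{prop:contraction}
There is $\Lambda>1$ such that $\Def(\lambda/\Lambda)\le\frac12\Def(\lambda)$ for all large $\lambda$.
\end{proposition}

\begin{proof}
Let $\Lambda\ge4$. The constants $C$ below do not depend on $\Lambda$. Suppose that the inequality fails for $\lambda_i\to\infty$, and put $\eps_i=2\Def(\lambda_i/\Lambda)$. Then $\eps_i>0$, $\eps_i\to0$, and there are test families $V^i$ at scale $\lambda_i$ with defect less than $\eps_i$. We work with $g_i$ and pass to subsequences freely.

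\textbf{Step 1: the limit.} By Proposition~\ref{prop:weighted} and interior estimates, $\eps_i^{-1}\Lie_{V^i_a}g_i$ converges on $\Cyl\times(-1,0)$ to a solution $h_a$. It has at most exponential growth, and $|h_a|\le Ce^{2|x|}$ at $t=-\frac12$.

By \eqref{eq:korn} and \eqref{eq:vector}, $V^i$ converges to a time-independent family $K$ of Killing fields. Since $W^i\to0$ on $U$, the family $K$ is a homomorphism, so it is standard. Next,
\[
\Lie_{W_{ab}}g=\Lie_{V_a}\Lie_{V_b}g-\Lie_{V_b}\Lie_{V_a}g-\Lie_{V_{[a,b]}}g .
\]
So \eqref{eq:korn}, \eqref{eq:vector} and the bound on the defect show that $\eps_i^{-1}W^i$ converges on $\Cyl\times(-1,0)$ to some $\bar W$, with
\begin{equation}\label{eq:cocycle}
\Lie_{\bar W_{ab}}\bar g=\Lie_{K_a}h_b-\Lie_{K_b}h_a-h_{[a,b]} .
\end{equation}
Apply $\tr_S$ and integrate over $\sph^m\times\{x\}$. Every term except the last is a divergence on the sphere. Since $[\g,\g]=\g$, we get $\int_{\sph^m\times\{x\}}\tr_Sh_a=0$ for all $a$ and $x$.

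\textbf{Step 2: improving the Lie derivatives.} Apply Lemma~\ref{lem:cylinder} to $h_a$, for $a$ in a basis of $\g$, to obtain fields $Y_a$. Transplant them, and replace $V^i$ by $V^i-\eps_iY_i$. We keep the notation $h$ and $\bar W$ for the new limits. Then \eqref{eq:cocycle} still holds, $\|\Lie_{V^i}g_i\|_{-1/2}\le C\eps_i$, and $|h|\le C|t|^\beta$ for $|x|\le2A\sqrt{|t|}$.

Integrate the second inequality of \eqref{eq:weighted} from $-\frac12$ to $-1/\Lambda$. Since $q\beta<1$, we obtain
\begin{equation}\label{eq:improved}
\limsup_i\eps_i^{-q}\|\Lie_{V^i}g_i\|_{-1/\Lambda}^q\le\frac C\Lambda\Bigl(1+\int_{1/\Lambda}^{1/2}s^{q\beta-2}\,ds\Bigr)\le C\Lambda^{-q\beta}.
\end{equation}

\textbf{Step 3: improving the brackets.} Consider $\bar W$ at time $-1/(2\Lambda)$, in the charts $\Phi_{\lambda_i/\Lambda}$. In the limit, these charts differ from the previous ones by a dilation of $\R^k$ and an isometry fixing $o$. By \eqref{eq:cocycle} and interior estimates for $h$, we have $\|\Lie_{\bar W}\bar g\|_{C^1(U)}\le C\Lambda^{-\beta}$ in the new charts. Let $\pi$ be the $L^2(U)$-orthogonal projection onto $\mathfrak k$. By \eqref{eq:korn},
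\begin{equation}\label{eq:projection}
\|\bar W-\pi\bar W\|_{C^1(U)}\le C\Lambda^{-\beta}.
\end{equation}

The Jacobi identity for $V^i$ gives $\sum_{\mathrm{cyc}}\bigl([K_a,\bar W_{bc}]+\bar W_{a,[b,c]}\bigr)=0$. As $\pi$ commutes with rotations of the sphere, $\pi\bar W$ is a $2$-cocycle of the semisimple algebra $\g$ with values in the finite-dimensional module $\mathfrak k$. By Whitehead's second lemma there are $Z_a\in\mathfrak k$, linear in $a$, with
\[
\pi\bar W_{ab}=[K_a,Z_b]-[K_b,Z_a]-Z_{[a,b]} .
\]
Transplant $Z$ and replace $V^i$ by $V^i-\eps_iZ_i$. This replaces $\bar W$ by $\bar W-\pi\bar W$. By \eqref{eq:transplant} and \eqref{eq:weighted}, it does not affect \eqref{eq:improved}.

The new families still converge to $K$, so they are test families at scale $\lambda_i/\Lambda$ for large $i$. By \eqref{eq:improved} and \eqref{eq:projection},
\[
\tfrac12\eps_i=\Def(\lambda_i/\Lambda)\le(C\Lambda^{-\beta}+o(1))\,\eps_i .
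\]
This is impossible if $\Lambda$ is large.
\end{proof}

\begin{theorem}\label{thm:symmetry}
There is an isometric action of $SO(m+1)$ on the flow which converges to the standard action under \eqref{eq:blowdown}. On the open dense set of principal orbits, the metric is locally a warped product $g_B+r^2g_{\sph^m}$ over a $k$-dimensional base.
\end{theorem}

\begin{proof}
For large $\lambda$ we have $\Def(\lambda)\le2^{-j}\Def(\Lambda^j\lambda)$ for all $j$, so $\Def(\lambda)=0$. Along a minimizing sequence, $\Lie_Vg\to0$ locally smoothly at time $-\lambda/2$, by Proposition~\ref{prop:weighted}. By \eqref{eq:korn} the fields subconverge to Killing fields on $M$. Their bracket relations hold on $\Phi_\lambda(U)$, hence everywhere. They generate an isometric action of $\operatorname{Spin}(m+1)$, which preserves every $g(t)$ by \cite{CZ06,Kot10}.

As $\lambda\to\infty$, these actions subconverge to standard ones, by the choice of $\eps_0$. Averaging $x_1,\dots,x_k$ over the group gives invariant functions that are close to $x_1,\dots,x_k$ on large compact sets. Their level sets are $m$-spheres on which the action is transitive and $\g$ acts faithfully. These spheres have isometry groups of maximal dimension, so they are round. The isotropy groups act trivially on their normal spaces, which are spanned by gradients of invariant functions. Thus these orbits are principal, and the action descends to $SO(m+1)$.

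Near a principal point, the fixed set of its isotropy group $SO(m)$ is a $k$-dimensional submanifold orthogonal to the orbits. This gives the warped product structure.

It remains to see that the action does not depend on $\lambda$. Let $\lambda'\in[\lambda,2\lambda]$. Near $p$, the orbits of both actions are tangent to the span of the top $m$ eigenvectors of $\Ric_{g(-\lambda)}$, so they coincide. A Killing field that is tangent to these orbits and vanishes on one of them has zero $1$-jet there. So the Killing fields tangent to the orbits form a space of dimension at most $\dim\g$, and the two algebras agree.
\end{proof}

At a principal point, the curvature operator is block diagonal with respect to $\Lambda^2TB\oplus(TB\otimes T\sph^m)\oplus\Lambda^2T\sph^m$. Its blocks are
\begin{equation}\label{eq:blocks}
\Rm_B,\qquad-\frac{\nabla_B^2r}r\otimes\mathrm{id},\qquad\frac{1-|\nabla r|^2}{r^2}\,\mathrm{id}.
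\end{equation}
The eigenvalues of the last two blocks are sectional curvatures, so they are nonnegative. If $k\le3$, every element of $\Lambda^2TB$ is simple, so $\Rm_B\ge0$ as well. By continuity we obtain case (i) of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:three}
If $k\le3$, then $\Rm\ge0$.
\end{corollary}

\section{Noncompact solutions}\label{sec:noncompact}
We first treat case (ii) of Theorem~\ref{thm:main}.

\begin{theorem}
If the linear mode is dominant, then the flow is $\Bry^{m+1}\times\R^{k-1}$ up to scaling.
\end{theorem}

\begin{proof}
Fix $t_0<0$ and a point $b\in\Bry^{m+1}$ with $y(b,t_0)$ large. For $v\in\R^{k-1}$ put $x_v=\psi_{t_0}(b,v)$. For $t\le t_0$ we have $y(b,t)\ge c(1+t_0-t)$, and hence $R(x_v,t)\le C/(1+t_0-t)$.

Fix $\eps>0$ and let $|v|,|v'|\le\ell$, where $\ell\to\infty$. At time $t_0-\eps\ell^2$ we have $y(b,\cdot)\gg\ell$. So Theorem~\ref{thm:BL}(a) shows that the distance from $x_v$ to $x_{v'}$ at that time is $|v-v'|+o(\ell)$. By \eqref{eq:distance}, it changes by at most $C\sqrt\eps\,\ell$ up to time $t_0$.

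As $\eps$ is arbitrary, the asymptotic cone of $g(t_0)$ contains an isometric copy of $\R^{k-1}$ through its vertex. By Toponogov's theorem, $g(t_0)$ splits off $\R^{k-1}$. Such splittings persist forward in time and $t_0$ is arbitrary, so the flow splits off $\R^{k-1}$.

The other factor is a sectional $\kappa$-solution with asymptotic shrinker $\sph^m\times\R$. By Corollary~\ref{cor:three} we have $\Rm\ge0$, and the last assertion of Theorem~\ref{thm:BL}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}(a)]
The Nash entropy does not decrease on passing to a cover, so we may assume that $M$ is simply connected. It suffices to show that $\Rm\ge0$, since the list is then that of \cite[Theorem~1.5]{LQSW26}.

By Ni's splitting theorem \cite{Ni04}, each time slice is the product of a compact manifold and a manifold diffeomorphic to a Euclidean space. If the compact factor is nontrivial, both factors have dimension at most three, and $\Rm\ge0$. So we may assume that $M$ is diffeomorphic to $\R^4$.

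An asymptotic shrinker is an orbifold with isolated singularities \cite{Bam20b}. A singular point would yield a strictly convex hypersurface $\sph^3/\Gamma$, with $\Gamma\ne1$, in some time slice of $M$. But such a hypersurface must be a sphere \cite{Esc86}. So the shrinker is smooth, nonflat and noncompact.

A shrinker with nonnegative sectional curvature and positive Ricci curvature is compact \cite{MW17}. Hence the universal cover of our shrinker splits off a line. By the classification in dimension three, the shrinker is $(\sph^m\times\R^k)/\Gamma$ with $m\in\{2,3\}$. Here $\Gamma$ is finite and acts freely on $\sph^m\times\{0\}$. Every compact subset of the shrinker embeds in $\R^4$. We claim that $\Gamma=1$.

If $m=2$ and $\Gamma\ne1$, we get an embedded $\R P^2\subset\R^4$ with flat normal bundle. This is impossible, since its normal Euler number must be $\pm2$ \cite{Mas69}.

If $m=3$, then $\Gamma$ acts trivially on $\R$, because $\R^4$ contains no closed one-sided hypersurface. So some time slice contains an arbitrarily long and precise neck with cross-section $\sph^3/\Gamma$, and the cross-sections separate $M$. The soul of that slice is a point, and the distance spheres about it are homeomorphic to $\sph^3$. Choose a part of the neck that is far from the soul, relative to the radius of the neck. There, all minimizing geodesics to the soul run almost along the axis, in the same direction. So one of the distance spheres is a Lipschitz graph over $\sph^3/\Gamma$, and $\Gamma=1$.

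Corollary~\ref{cor:three} now gives $\Rm\ge0$.
\end{proof}

\section{Compact solutions}\label{sec:compact}
In this section the quadratic mode is dominant and has full rank. We show that early time slices look like round balls in $\R^k$ at the scale of their diameter. This makes $\Rm_B$ small compared with $R$.

Up to a constant factor, $r^2$ is the sum of the squared lengths of an orthonormal basis of rotation fields. So $w=r^2/(2(m-1))$ is smooth on $M$. Since $\mathfrak{so}(m)$ is a maximal subalgebra of $\g$, all orbits in $\{r>0\}$ are $m$-dimensional. On this set \eqref{eq:blocks} shows that $|\nabla r|\le1$, and that $r$ is concave along geodesics orthogonal to the orbits. The Ricci flow equation $\partial_tr=\Delta_Br-(m-1)(1-|\nabla r|^2)/r$ gives
\begin{equation}\label{eq:w}
\Box w=-1-\frac{|\nabla w|^2}w,\qquad\frac{|\nabla w|^2}w\le2,\qquad\partial_tw\le-1+|\nabla r|^2 .
\end{equation}

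In the charts of Theorem~\ref{thm:BL}(b), the orbits are tangent to the top eigenspace of $\Ric$. They are therefore graphs of size $O(1/\log|t|)$ over the coordinate spheres. Comparing areas, we find $C_1$ such that, for every $D$ and all sufficiently negative $t$,
\begin{equation}\label{eq:inner}
\Bigl|\frac w{|t|}-1+\frac{a\varrho^2}{\log|t|}\Bigr|\le\frac{C_1(1+\varrho)}{\log|t|}\qquad\text{on }\{\varrho\le D\}.
\end{equation}

Fix $\eps\in(0,\frac1{10})$. Given a very negative time $t_1$, put
\[
L=\log|t_1|,\qquad z=\varrho\sqrt{a/L},\qquad\mathcal Z=\{(x,t):t\le t_1,\ z^2\le1-3\eps\}.
\]

\begin{lemma}\label{lem:barrier}
If $t_1$ is sufficiently negative, then $w\ge(1-z^2-2\eps)|t|$ for all $t\le t_1$.
\end{lemma}

\begin{proof}
By \cite[Lemma~8.3]{Per02} there is $C_0$ such that $s=d_t(p,\cdot)-C_0\sqrt{|t|}$ satisfies $\Box s\ge0$ on $\{\varrho\ge1\}$, in the barrier sense. Choose a smooth convex function $G$ with $G=0$ on $[0,1-\eps]$ and $G'=4$ on $[1-0.9\eps,\infty)$. Put
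\[
b=\frac{(1+\eps)a}L,\qquad\xi=\frac{bs^2}{|t|},\qquad F(\xi)=1+Nb-\xi-G(\xi),\qquad f(s,t)=|t|F(\xi).
\]
Then
\[
f_t-f_{ss}=-1-Nb-(\xi G'-G)-b(2F'+4\xi F''),\qquad\frac{f_s^2}f=\frac{4b\xi F'^2}F .
\]
For $\xi\le1-0.9\eps$ we have $F\ge\eps/2$ and $\xi G'-G\ge0$. For larger $\xi$ we have $\xi G'-G\ge3$. So we can choose $N=N(\eps)$ such that, for all small $b$,
\begin{equation}\label{eq:subsolution}
f_t-f_{ss}<-1-\min\{2,f_s^2/f\}\qquad\text{where }f>0 .
\end{equation}

Choose $D>C_0+1$ with
\[
(1+\eps)a\bigl((D-C_0)^2-N\bigr)>aD^2+C_1(1+D),
\]
and then take $t_1$ very negative. By \eqref{eq:inner}, $w>f$ on $\{\varrho=D,\ t\le t_1\}$. On $\{\varrho\ge D,\ f\ge0\}$, the function $\varrho$ is bounded and $f/|t|$ is at most a constant less than $1$. So \eqref{eq:blowdown} gives $w>f$ on this set as $t\to-\infty$.

At a first touching point with $f>0$, we would have $|\nabla w|=|f_s|$ and $\Box w\le f_t-f_{ss}$, since $f_s<0$ and $\Box s\ge0$. This contradicts \eqref{eq:w} and \eqref{eq:subsolution}. There is also no touching point with $w=f=0$, because there $\nabla w=0$ and $f_s\ne0$. Hence $w\ge f$ on $\{\varrho\ge D,\ t\le t_1\}$.

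If $\varrho\ge D$ and $z^2\le1-2\eps$, then $\xi\le(1+\eps)z^2\le1-\eps$, so $F\ge1-z^2-\eps$. For $\varrho\le D$ the assertion follows from \eqref{eq:inner}, and for $z^2\ge1-2\eps$ it is trivial.
\end{proof}

\begin{lemma}\label{lem:neck}
If $t_1$ is sufficiently negative, then $|\nabla r|^2\le C(\eps)/L$ and $|t|R<m/\eps$ on $\mathcal Z$. Moreover, $(x,t)\in\mathcal Z$ implies $(x,t')\in\mathcal Z$ for all $t'\le t$.
\end{lemma}

\begin{proof}
By \eqref{eq:inner} and concavity along minimizing geodesics from the orbit of $p$,
\begin{equation}\label{eq:rupper}
r\le C\sqrt{|t|}\,(1+\varrho/L)\qquad\text{for }t\le t_1 .
\end{equation}
By Lemma~\ref{lem:barrier}, $r>0$ within distance $c(\eps)\sqrt{|t|L}$ of any point of $\mathcal Z$. Concavity along the geodesic in the direction $-\nabla r$ gives the gradient bound.

As long as $|t|R\le m/\eps$ along a worldline, \eqref{eq:distance} gives $-\partial_td_t(p,x)\le C(\eps)|t|^{-1/2}$. Backward in time, the radius of $\mathcal Z$ grows at a rate of order $L^{1/2}|t|^{-1/2}$, which is much larger. So the last assertion follows from the curvature bound.

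Suppose that the curvature bound fails for a sequence $t_1\to-\infty$. For each fixed $t_1$, \eqref{eq:blowdown} gives $|t|R\to m/2$ on $\mathcal Z$ as $t\to-\infty$. So there is a first time $t'$ at which $|t'|R=m/\eps$ at some $(x,t')\in\mathcal Z$. Rescale about this point so that $t'=-1$.

By the preceding paragraph, at each rescaled time $t<-1$, any ball of fixed radius about $x$ eventually lies in $\mathcal Z$. Together with Lemma~\ref{lem:curvature}, this gives a complete ancient limit with bounded curvature and $R(x,-1)=m/\eps$.

In the limit, $r$ is finite by \eqref{eq:rupper}, $w\ge\eps|t|$, and $\nabla r=0$. So the universal cover is the product of a round shrinking $\sph^m$ and another ancient flow. The Nash entropy is additive on products, and on the first factor it tends to $\log\Theta_m$. By \eqref{eq:entropy} the second factor has zero entropy, so it is flat. Therefore $R(x,-1)=m/(2w)\le m/(2\eps)$, a contradiction.
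\end{proof}

\begin{lemma}\label{lem:ball}
The manifold $M$ is compact. With $\ell(t)=\sqrt{|t|\log|t|/a}$, the spaces $(M,\ell(t)^{-2}g(t))$ converge to the closed unit ball of $\R^k$ in the Gromov--Hausdorff sense as $t\to-\infty$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\eps$. Write $\ell=\ell(t_1)$, fix a large $D$, and put $t_0=t_1L/D^2$. Then $\log|t_0|=(1+o(1))L$ as $t_1\to-\infty$. Let $\Omega$ be the time-$t_1$ slice of $\mathcal Z$. By Lemma~\ref{lem:neck} and \eqref{eq:distance},
\begin{equation}\label{eq:distortion}
0\le d_{t_0}(x,y)-d_{t_1}(x,y)\le C\ell/D\qquad\text{for }x,y\in\Omega .
\end{equation}
In particular, $\varrho(x,t_0)\le CD$ on $\Omega$.

Integrate the last inequality of \eqref{eq:w} along the worldline of $x\in\Omega$, and use \eqref{eq:inner} at time $t_0$. This gives
\[
w(x,t_1)+t_1\le w(x,t_0)+t_0+\frac{C|t_0|}L\le|t_1|\Bigl(-z(x,t_1)^2+\frac CD+o(1)\Bigr).
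\]
Let $t_1\to-\infty$, then $D\to\infty$, and then $\eps\to0$. With Lemma~\ref{lem:barrier}, we obtain $w/|t_1|=1-z^2+o(1)$ at time $t_1$, uniformly on $\{z\le z_0\}$ for each $z_0<1$.

Along a minimizing geodesic from the orbit of $p$, the function $r$ is concave and nonnegative. After rescaling, it converges to $\sqrt{1-z^2}$ on $[0,1)$. So such a geodesic has length at most $(1+o(1))\ell$. Thus $M$ is compact, and $\Omega$ is $(3\eps+o(1))\ell$-dense in $(M,g(t_1))$.

By \eqref{eq:blowdown}, $B_{t_0}(p,2\ell)$ is within Gromov--Hausdorff distance $C\ell/D$ of a Euclidean $k$-ball. Since distances decrease in time, and by \eqref{eq:distortion}, the set $\Omega$ lies between the time-$t_0$ balls about $p$ of radii $\sqrt{1-3\eps}\,\ell$ and $(1+C/D)\ell$. The lemma follows from \eqref{eq:distortion}, with the limits taken in the same order.
\end{proof}

We can now prove case (iii) of Theorem~\ref{thm:main}.

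\begin{theorem}
If the quadratic mode is dominant and has full rank, then $\Rm\ge0$.
\end{theorem}

\begin{proof}
We first claim that
\begin{equation}\label{eq:basesmall}
\sup\frac{|\Rm_B|}R\to0\qquad\text{as }t\to-\infty,
\end{equation}
where the supremum is over the principal points. Let $x_i$ be principal points and let $t_i\to-\infty$. We have $R(x_i,t_i)^{-1/2}=o(\ell(t_i))$. Otherwise Lemma~\ref{lem:curvature} would give $R(p,t_i)\le C\ell(t_i)^{-2}$ along a subsequence, contrary to \eqref{eq:blowdown}.

Near any point of the closed unit ball in $\R^k$ there are $k-1$ pairs of points of the ball with the following property. The comparison angles at the given point are arbitrarily close to $\pi$ within each pair, and arbitrarily close to $\pi/2$ between different pairs. Lift these pairs to $(M,g(t_i))$ using Lemma~\ref{lem:ball}. Their orbits have diameter $o(\ell(t_i))$ by \eqref{eq:rupper}. Join $x_i$ to these orbits by shortest geodesics, which are orthogonal to the orbit of $x_i$.

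Rescale by $R(x_i,t_i)$ and take a diagonal subsequence. By Lemma~\ref{lem:curvature} the slices converge smoothly. By Toponogov's theorem the geodesics converge to $k-1$ orthogonal lines, which split off. So the $k$-dimensional spaces $T_{x_i}B$ contain $k-1$ directions that converge into the nullity of the curvature tensor. This proves \eqref{eq:basesmall}.

By continuity, the curvature operator at every point has a block decomposition as in \eqref{eq:blocks}, in which the last two blocks are nonnegative and the first satisfies \eqref{eq:basesmall}. Let $\eta>0$. Suppose that at some point $\Rm+\eta R\,\mathrm{id}\ge0$, with a unit null vector $\varphi$. Then $\varphi\in\Lambda^2TB$.

Choose an eigenbasis $\varphi_\alpha$ adapted to the blocks, with eigenvalues $\mu_\alpha$. The term $\Rm^\#(\varphi,\varphi)$ in Hamilton's evolution equation \cite{Ham86} is a positive multiple of
\[
\sum_{\alpha,\gamma}\mu_\alpha\mu_\gamma\langle[\varphi_\alpha,\varphi_\gamma],\varphi\rangle^2 .
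\]
The terms with exactly one index in the first block vanish. Those with no index in it are nonnegative. The remaining terms are bounded below by $-C\eta R|\Rm_B|$. So the reaction term of $\Rm+\eta R\,\mathrm{id}$, evaluated on $\varphi$, is at least
\[
-C\eta R|\Rm_B|+2\eta|\Ric|^2\ge\eta R\Bigl(\frac2nR-C|\Rm_B|\Bigr).
\]

By \eqref{eq:basesmall}, this is positive for $t\le t_2$, where $t_2$ does not depend on $\eta$. Also by \eqref{eq:basesmall}, $\Rm+\eta R\,\mathrm{id}>0$ at all sufficiently negative times. Since $M$ is compact, the maximum principle preserves this inequality up to time $t_2$. Letting $\eta\to0$ gives $\Rm\ge0$ for $t\le t_2$, and hence for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}(b)]
Here $k\le2$, so the flow is a $\kappa$-solution by Corollary~\ref{cor:three}. If $k=1$, it is Perelman's solution by \cite[Theorem~1.2]{Heb26}. If $k=2$, it is a Bamler--Lai oval by \cite[Corollary~1.3 and Theorem~1.5]{LQSW26}.
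\end{proof}

\begin{thebibliography}{LQSW26}
\small
\bibitem[ABDS22]{ABDS22} S.~Angenent, S.~Brendle, P.~Daskalopoulos and N.~\v Se\v sum, \emph{Unique asymptotics of compact ancient solutions to three-dimensional Ricci flow}, Comm. Pure Appl. Math. 75 (2022).
\bibitem[ADS19]{ADS19} S.~Angenent, P.~Daskalopoulos and N.~\v Se\v sum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).
\bibitem[Bam20a]{Bam20a} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem[Bam20b]{Bam20b} R.~Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[Bam21]{Bam21} R.~Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.
\bibitem[BL26]{BL26} R.~Bamler and Y.~Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.
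\bibitem[Bre20]{Bre20} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).
\bibitem[BDNS23]{BDNS23} S.~Brendle, P.~Daskalopoulos, K.~Naff and N.~\v Se\v sum, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).
\bibitem[BN23]{BN23} S.~Brendle and K.~Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).
\bibitem[CN09]{CN09} J.~Carrillo and L.~Ni, \emph{Sharp logarithmic Sobolev inequalities on gradient solitons and applications}, Comm. Anal. Geom. 17 (2009).
\bibitem[CMZ21]{CMZ21} P.-Y.~Chan, Z.~Ma and Y.~Zhang, \emph{Ancient Ricci flows with asymptotic solitons}, arXiv:2106.06904.
\bibitem[CZ06]{CZ06} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
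\bibitem[DHS12]{DHS12} P.~Daskalopoulos, R.~Hamilton and N.~\v Se\v sum, \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. 91 (2012).
\bibitem[Den26]{Den26} Y.~Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.
\bibitem[Esc86]{Esc86} J.-H.~Eschenburg, \emph{Local convexity and nonnegative curvature: Gromov's proof of the sphere theorem}, Invent. Math. 84 (1986).
\bibitem[Ham86]{Ham86} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem[Heb26]{Heb26} A.~G.~Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.
\bibitem[KL08]{KL08} B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).
\bibitem[Kot10]{Kot10} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).
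\bibitem[LQSW26]{LQSW26} W.-Q.~Li, Y.~Qu, X.~Song and L.~Wu, \emph{On the classification of four-dimensional $\kappa$-solutions to the Ricci flow}, arXiv:2612.33116.
\bibitem[MZ21]{MZ21} Z.~Ma and Y.~Zhang, \emph{Perelman's entropy on ancient Ricci flows}, J. Funct. Anal. 281 (2021).
\bibitem[Mas69]{Mas69} W.~Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. 31 (1969).
\bibitem[MW17]{MW17} O.~Munteanu and J.~Wang, \emph{Positively curved shrinking Ricci solitons are compact}, J. Differential Geom. 106 (2017).
\bibitem[Ni04]{Ni04} L.~Ni, \emph{Ricci flow and nonnegativity of sectional curvature}, Math. Res. Lett. 11 (2004).
\bibitem[Per02]{Per02} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\end{thebibliography}
\end{document}
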